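\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{corr}{Corollary}[section]
\newtheorem{ex}{Example}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{dvol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\QQ}{{\sf Q}}
\newcommand{\Rho}{{\sf P}}
\newcommand{\J}{{\sf J}}

\title{Holographic formulas for $Q$-curvature and the Pfaffian}
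\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Juhl's holographic formula for $Q$-curvatures to all
asymptotically hyperbolic metrics, defining functions and orders. We
then refine it to an explicit pointwise decomposition of the critical
$Q$-curvature into the Pfaffian, local conformal invariants and a
divergence, in every even dimension. We also prove Juhl's conjectured
decomposition of the extrinsic $Q$-curvature and the hypersurface case
of a conjecture of Case, Graham, Kuo, Tyrrell and Waldron, and we
settle a conjecture of Juhl and {\O}rsted.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and formulation of the main results}

This paper continues the study of the holographic formula for
$Q$-curvature, due to Graham and Juhl \cite{GJ} in the critical case
and to Juhl \cite{J-holo} in general.

Let $(M,h)$ be a Riemannian manifold of dimension $n\ge2$. Branson's
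$Q$-curvatures \cite{B} are read off from the GJMS operators
$P_{2N}=\Delta^N+\cdots$ \cite{GJMS} by
$P_{2N}(1)=(-1)^N(\frac n2-N)Q_{2N}$. The critical one, $Q_n$, is
obtained by continuation in the dimension. The main theorem of
\cite{J-holo} asserts that
\begin{equation}\label{juhl}
4Nc_NQ_{2N}=\sum_{j=0}^{N-1}(2N-2j)\,
\T_{2j}^*\left(\tfrac n2-N\right)(v_{2N-2j}),\quad
c_N=\frac{(-1)^N}{2^{2N}N!(N-1)!},
\end{equation}
where $2N\le n$ if $n$ is even. The functions $v_{2j}$ and the
operators $\T_{2j}(\lambda)$ come from a Poincar\'e--Einstein metric in
normal form. Another proof is in \cite{JO-shift}, and formulas of a
different type are in \cite{J-ex,FG-J}. For even $n$, Juhl and
{\O}rsted \cite{JO} found an analog for singular Yamabe metrics.

We improve \eqref{juhl} in two ways. First we remove the restrictions
on the metric and the order. Then we replace the leading term $v_n$ of
the critical formula by the Pfaffian and explicit conformal invariants.

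Let $g$ be a smooth metric on a collar with boundary $M$, inducing $h$
on $M$. Let $\sigma$ be a defining function with $|d\sigma|_g=1$ on
$M$, so that $g_+=\sigma^{-2}g$ is \emph{asymptotically hyperbolic}.
The flow of $\operatorname{grad}\sigma/|d\sigma|^2$ identifies the
collar with $[0,\varepsilon)\times M$ in such a way that
\[
\sigma=s,\qquad g=a^{-1}ds^2+h_s,\qquad a=|d\sigma|_g^2.
\]
Define $v$ by $\vol(g)=v\,ds\vol(h)$ and put $b=av$. We write $\phi_j$
for the coefficient of $s^j$ in the Taylor series of a function $\phi$;
it is zero for $j<0$. The operators $\T_j(\lambda)$ on $M$ are defined
by $\T_0=1$ and the requirement that $\sum_js^{\lambda+j}\T_j(\lambda)f$
solve $-\Delta_{g_+}u=\lambda(n-\lambda)u$ formally. Set
\begin{equation}\label{Qdef}
\QQ_N=-2N\Res_{\lambda=\frac{n-N}2}\big(\lambda^{-1}\T_N(\lambda)(1)\big),
\qquad Q_{2N}=\frac{\QQ_{2N}}{4Nc_N}.
\end{equation}
These functions depend only on $g_+$ and $h$. For
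Poincar\'e--Einstein metrics, $Q_{2N}$ is Branson's $Q$-curvature
\cite{GZ}. For singular Yamabe metrics and $2\le N\le n$, $\QQ_N$ is a
nonzero constant multiple of the extrinsic $Q$-curvature of Gover and
Waldron (\cite{GW}, \cite[Theorem 4]{JO}). For the metrics induced on
minimal submanifolds of Poincar\'e--Einstein spaces one obtains the
extrinsic $Q$-curvatures of Case, Graham and Kuo \cite{CGK}.

\begin{thm}\label{A}
For every asymptotically hyperbolic metric $\sigma^{-2}g$ and every
$N\ge1$,
\begin{equation}\label{holo}
\QQ_N=\sum_{j=0}^{N-1}\T_j^*\left(\tfrac{n-N}2\right)
\Big(\tfrac{n+N}2\,v_{N-j}-\left(\tfrac{n-N}2+j\right)b_{N-j}\Big).
\end{equation}
\end{thm}

Given $g_+$ and $h$, there is a unique defining function $r$ near $M$
with $a=1$ \cite{GL}. It yields the \emph{normal form}
\[
g_+=r^{-2}(dr^2+h_r),\qquad h_r=h+rh_{(1)}+r^2h_{(2)}+\cdots.
\]
Here $b=v$, so the argument of $\T_j^*$ in \eqref{holo} is
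$(N-j)v_{N-j}$. Thus Theorem \ref{A} contains \eqref{juhl}.

For the refinement we need more notation. Let $\delta^I_J$ be the
generalized Kronecker symbol (a determinant), and normalize curvature
tensors so that $R_{ij}{}^{kl}=\delta_{ij}^{kl}$ on the unit sphere. Put
\[
\Pf_\ell(R)=\frac1{4^\ell\ell!}\,
\delta^{i_1\dots i_{2\ell}}_{j_1\dots j_{2\ell}}
R_{i_1i_2}{}^{j_1j_2}\cdots R_{i_{2\ell-1}i_{2\ell}}{}^{j_{2\ell-1}j_{2\ell}}.
\]
For $n=2m$, the Pfaffian $\Pf(h)=\Pf_m(R(h))$ integrates to
$(2\pi)^m\chi(M)$. The tensor
$\RR_{ij}{}^{kl}=R(g_+)_{ij}{}^{kl}+\delta_{ij}^{kl}$ vanishes for
hyperbolic metrics. We call $g_+$ \emph{even} if $h_{(j)}=0$ for all odd
$j<n$. For such metrics we define
\begin{equation}\label{Pdef}
\PP_\ell=\lim_{r\to0}\;r^{-n}\prod_{k=\ell}^{m-1}
\big(\Delta_{g_+}+2k(n-2k)\big)\Pf_\ell(\RR),\qquad 1\le\ell\le m.
\end{equation}

\begin{thm}\label{B}
Let $n=2m$ and let $g_+$ be even. Then the limits \eqref{Pdef} exist,
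the densities $\PP_\ell\vol(h)$ depend only on $g_+$, and
\begin{equation}\label{DS}
Q_n=2^{m-1}(m-1)!\,\big(\Pf(h)-\DD\big)
-\sum_{\ell=1}^m(-1)^{m-\ell}\,2^{\ell-1}(\ell-1)!\,\PP_\ell,
\end{equation}
where $\DD$ is the explicit divergence \eqref{Ddef}. For the
Poincar\'e--Einstein metric of any $(M,h)$, we have $\PP_1=0$, and
$\PP_\ell$ is the restriction to $M$ of
$\tilde\Delta^{m-\ell}\Pf_\ell(\tilde R)$, formed with the
Fefferman--Graham ambient metric.
\end{thm}

In particular, every closed Riemannian manifold of dimension $n=2m$
satisfies
\begin{equation}\label{GB}
(2\pi)^m\chi(M)=\int_M\Big(\frac{Q_n}{2^{m-1}(m-1)!}
+\sum_{\ell=2}^m(-2)^{\ell-m}\frac{(\ell-1)!}{(m-1)!}\,\PP_\ell\Big)\vol(h).
\end{equation}
That Branson's $Q_n$ has some decomposition of the type \eqref{DS}
follows from Alexakis' solution \cite{A} of the Deser--Schwimmer
conjecture. Our proof does not use that result. To our knowledge,
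explicit decompositions were available only for locally conformally
flat metrics \cite{GJ}, in low dimensions (see \cite{CL} for $n=8$), and
for Einstein metrics. The last case is the closest to ours: Case,
Khaitan, Lin, Tyrrell and Yuan introduced the ambient invariants
$\PP_\ell$ and proved \eqref{GB} for Einstein $h$
\cite[Theorem 1.2]{CKLTY}. They treat analogs for submanifolds in
\cite{CKLTY2}. Theorem \ref{B} comes from a refinement of \eqref{juhl}
which holds for all $N$ (Theorem \ref{allN}).

Next we drop evenness. A \emph{natural} tensor of $(g_+,h)$ is a linear
combination of contractions of products of the tensors $\nabla^iR(h)$
and $\nabla^ih_{(j)}$, $j\ge1$. These factors have \emph{order} $i+2$ and
$i+j$, and orders add under products. A natural scalar $I$ of order $n$
is a \emph{local conformal invariant} if $I\vol(h)$ depends only on
$g_+$. It is a \emph{global conformal invariant} if its integral over
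closed $M$ depends only on $g_+$. A \emph{natural divergence} is the
divergence of a natural vector field.

\begin{thm}\label{C}
For every $n\ge2$, each global conformal invariant of asymptotically
hyperbolic metrics is the sum of a constant multiple of $\Pf(h)$, a
local conformal invariant and a natural divergence. For odd $n$ the
first term is absent. This applies to $\QQ_n$.
\end{thm}

For general integrands in even dimension the proof uses \cite{A}. For
$\QQ_n$ it is constructive and independent of \cite{A}.

\begin{corr}\label{sub}
\begin{itemize}
\item[(a)] In every dimension $n$, the critical extrinsic $Q$-curvature
of Gover and Waldron is the sum of a multiple of the Pfaffian (absent
for odd $n$), a local conformal invariant of the hypersurface and a
natural divergence.
\item[(b)] In every even dimension and every codimension, the critical
extrinsic $Q$-curvature of \cite{CGK} satisfies \eqref{DS}, and the
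$\PP_\ell$ are local conformal invariants of the submanifold.
\item[(c)] Every natural scalar of order $n$ on $n$-dimensional
hypersurfaces whose integral is conformally invariant decomposes as in
{\rm(a)}.
\end{itemize}
\end{corr}

Juhl \cite{J-P} proved (a) for $n=4$ and conjectured it for larger even
$n$. Part (b) supplies the decomposition which is assumed in the main
theorem of \cite{CGKTW} and verified there for $n=2,4$. Part (c) proves
\cite[Conjecture 1.1]{CGKTW} in codimension one. That conjecture was
known for $n=2,4$, and for a special class of integrands \cite{MN}. We
do not prove it for general integrands in higher codimension.

Our last result concerns the singular Yamabe condition
$\scal(\sigma^{-2}g)=-n(n+1)+O(\sigma^{n+1})$. Let $\J=\scal(g)/2n$ and
$(n+1)\rho=-\Delta_g\sigma-\sigma\J$. In our normalization, the formula
of \cite[Theorem 11.1]{JO} for even $n$ is
\begin{equation}\label{JOf}
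\QQ_n=\sum_{j=0}^{n-1}\T_j^*(0)\left(
\frac{(n-1)(n-j)v_{n-j}+2j(v\J)_{n-j-2}}{n-1-2j}\right).
\end{equation}
It has subcritical analogs. For odd $n$ one denominator is zero.
Conjecture 11.4 of \cite{JO} predicts that the corresponding term does
not contribute and that the formulas remain valid.

\begin{thm}\label{D}
Let $n\ge3$ be odd, put $\mu=\frac{n+1}2$, and assume the singular
Yamabe condition.
\begin{itemize}
\item[(i)] We have $\mu v_\mu+(v\J)_{\mu-2}=0$. Hence the singular
fraction in \eqref{JOf} has vanishing numerator.
\item[(ii)] Formula \eqref{JOf} holds if this fraction is given the
value $(n-1)(v\rho)_{\mu-1}-(v\J)_{\mu-2}$. For $n=3$ the term may be
omitted.
\item[(iii)] If $\mu\le N\le n$ and $N\ne\mu+1$, there are data
$(g,\sigma)$ with $v=1$ and $\J=O(s^\infty)$ for which $\QQ_N$ is not
identically zero.
\end{itemize}
\end{thm}

So for odd $n\ge5$ the singular term cannot be omitted, and no change
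of the numerical coefficients in \eqref{JOf} can compensate for
omitting it.

Section \ref{master} proves Theorem \ref{A}, and Section \ref{pfaff}
proves Theorem \ref{B}. Theorem \ref{C} and its corollary are the
subject of Section \ref{general}. Section \ref{odd} contains the proof
of Theorem \ref{D}.

\section{Master relations}\label{master}

All our assertions are identities between local quantities, so we may
assume that $M$ is closed. Integrals over $M$ and adjoints refer to
$\vol(h)$, and Laplacians are non-positive. With $\theta=s\partial_s$
we have
\begin{equation}\label{L}
\LL_\lambda:=v\big(\Delta_{g_+}+\lambda(n-\lambda)\big)
=(\theta-n)\,b\,\theta+s^2D_s+\lambda(n-\lambda)v,
\end{equation}
where $D_s=\dv_h(v\,h_s^{-1}d\,\cdot)$ is self-adjoint on $M$. Since
$v_0=b_0=1$,
\begin{equation}\label{ind}
\LL_\lambda(s^{\lambda+j}f)=j(2\lambda+j-n)s^{\lambda+j}f+O(s^{\lambda+j+1}).
\end{equation}
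Hence $\T_j(\lambda)$ is determined recursively. It is rational in
$\lambda$, with at most simple poles at the points $\frac{n-i}2$,
$1\le i\le j$. Moreover,
\begin{equation}\label{F}
\LL_\lambda(s^\lambda)=\lambda s^\lambda F,\qquad
F=\theta b+(n-\lambda)(v-b)=O(s).
\end{equation}
Thus $\T_j(\lambda)(1)=\lambda t_j(\lambda)$ for $j\ge1$, where
$w=\sum_{j\ge1}s^{\lambda+j}t_j(\lambda)$ solves
$\LL_\lambda w=-s^\lambda F$. The $t_j$ also have at most simple poles at
those points, and $\QQ_N$ is $-2N$ times the residue of $t_N$ at
$\frac{n-N}2$.

Suppose that $\sigma'$ is a second defining function inducing the same
$h$. For generic $\lambda$, uniqueness of formal solutions gives
$w'=w+(s^\lambda-s'^\lambda)/\lambda$. Expanding in the new coordinates
shows that $t_N'-t_N$ is regular at $\frac{n-N}2$. So $\QQ_N$ depends only
on $(g_+,h)$.

As in \cite{GZ,GJ,J-holo}, the basic tool is Green's formula.

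\begin{prop}\label{green}
Let $\phi$ and $\psi$ be formal power series in $s$ with coefficients in
$C^\infty(M)$, each multiplied by an arbitrary power of $s$. Then
\[
\int_M(\phi\LL_\lambda\psi-\psi\LL_\lambda\phi)
=(\theta-n)\int_Mb\,(\phi\,\theta\psi-\psi\,\theta\phi).
\]
In particular, the left-hand side contains no term in $s^n$.
\end{prop}

\begin{proof}
Use \eqref{L}, the product rule and the self-adjointness of $D_s$.
\end{proof}

Taking $\phi=1$ and a formal eigenfunction $\psi$ gives
\[
\sum_{j=0}^N\T_j^*(\lambda)\big((\lambda+N-n)(\lambda+j)b_{N-j}
+\lambda(n-\lambda)v_{N-j}\big)=0.
\]
For even metrics in normal form these are the master relations of
\cite{J-holo}. A different choice of $\phi$ and $\psi$ treats the critical
and the non-critical orders at once.

\begin{proof}[Proof of Theorem \ref{A}]
At $\lambda=\frac{n-N}2$ the finite sums
\[
\phi=\sum_{j=0}^{N-1}s^{\lambda+j}\T_j(\lambda)f,\qquad
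\psi=\sum_{j=1}^{N-1}s^{\lambda+j}t_j(\lambda)
\]
are regular. By \eqref{ind} and the definition of $\QQ_N$,
\[
\LL_\lambda\phi=O(s^{\lambda+N}),\qquad
\LL_\lambda\psi=-s^\lambda F+\QQ_Ns^{\lambda+N}+O(s^{\lambda+N+1}).
\]
Since $2\lambda+N=n$ and $\psi=O(s^{\lambda+1})$, we have
$\psi\LL_\lambda\phi=O(s^{n+1})$. Proposition \ref{green} therefore gives
$\int_Mf\QQ_N=\sum_{j<N}\int_MF_{N-j}\T_j(\lambda)f$ for all $f$, that is,
\begin{equation}\label{QF}
\QQ_N=\sum_{j=0}^{N-1}\T_j^*\left(\tfrac{n-N}2\right)(F_{N-j}).
\end{equation}
Finally, $F_i=(n-\lambda)v_i+(\lambda+i-n)b_i$ by \eqref{F}.
\end{proof}

We record a fact for later use. A natural differential operator $A$ on
functions can be written as $A(1)+B\circ d$ with natural $B$. Hence
\begin{equation}\label{adj}
A^*(\phi)-\phi\,A(1)\quad\text{is a natural divergence}
\end{equation}
for every natural scalar $\phi$. In normal form this applies to
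$\T_j(0)$, and $\T_j(0)(1)=0$ for $1\le j<n$. In particular,
$\int_M\QQ_n=n\int_Mv_n$. The latter integral is the coefficient of
$\log(1/\varepsilon)$ in the volume of $\{\varepsilon<r<\varepsilon_0\}$,
which does not depend on the defining function (compare \cite{G}).
Therefore $\QQ_n$ is a global conformal invariant.

\section{Holographic formulas and the Pfaffian}\label{pfaff}

In this section $g_+$ is in normal form. We use $g_+$-orthonormal frames
with $e_0=\nu=-r\partial_r$, and orders of vanishing of tensors refer to
such frames. The tensor $\nabla\nu$ is symmetric, and
\begin{equation}\label{K}
\nabla_i\nu^j=\delta_i^j-\nu_i\nu^j+K_i^j,\qquad
K=-\tfrac r2\,h_r^{-1}\partial_rh_r,\qquad K\nu=0.
\end{equation}
Note that $v\tr K=-r\partial_rv$. Write $(\RR^pK^q)_I^J$ for the product
of $p$ factors $\RR$ and $q$ factors $K$, with lower indices
$I=(i_1,\dots,i_{2p+q})$ and upper indices $J$. Define
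\[
A_{p,q}=\frac{\delta^I_J(\RR^pK^q)_I^J}{4^pp!},\qquad
V_{p,q}^i=\frac{\delta^{iI}_{jJ}\,\nu^j(\RR^pK^q)_I^J}{4^pp!}.
\]
The function $B_{p,q}=\langle V_{p,q},\nu\rangle$ is the part of the sum
$A_{p,q}$ in which no index is $0$. Put $C_{p,q}=A_{p,q}-B_{p,q}$. Then
$C_{0,q}=0$ and $A_{p,0}=\Pf_p(\RR)$. Let $A_k$, $B_k$, $C_k$, $V_k$ denote the
sums of these quantities over $p+q=k$.

The fields $V_{p,q}$ are variants of Chern's transgression forms
\cite{C}. The way we combine them was suggested by Chern--Simons
gravity, whose holographic anomaly is the Euler density \cite{BOT}. The
following identity is the key step.

\begin{prop}\label{key}
For all $k\ge0$,
\[
\dv V_k=(n-2k)A_k+A_{k+1}-\Pf_{k+1}(\RR).
\]
\end{prop}

\begin{proof}
We compute $\nabla_iV^i_{p,q}$ by the product rule. The derivatives of
$\RR$ drop out by the second Bianchi identity. By \eqref{K} and
$\delta^{iI}_{iJ}=(n+1-2p-q)\delta^I_J$, the derivative of $\nu$
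contributes
\[
(n+1-2p-q)A_{p,q}-B_{p,q}+A_{p,q+1}.
\]
The Ricci identity and \eqref{K} give
\begin{equation}\label{cod}
\nabla_iK_c^l-\nabla_cK_i^l=\RR_{ic}{}^{l0}+\nu_cK_i^l-\nu_iK_c^l.
\end{equation}
The derivatives of the $q$ factors $K$ therefore contribute
\[
\frac q{2\cdot4^pp!}\,\delta^{icI}_{0lJ}
\big(-\RR_{ic}{}^{0l}+\nu_cK_i^l-\nu_iK_c^l\big)(\RR^pK^{q-1})_I^J.
\]
The last two terms in the bracket yield $-qB_{p,q}$. For the first,
consider a nonzero summand of $C_{p+1,q-1}$. The index $0$ occurs exactly
once among the upper indices of its factors. It cannot occur on a factor
$K$, so it occupies one of the $2(p+1)$ upper slots of the factors $\RR$.
All these slots give the same sum, whence
\[
C_{p+1,q-1}=\frac{2(p+1)}{4^{p+1}(p+1)!}\,
\delta^{icI}_{0lJ}\RR_{ic}{}^{0l}(\RR^pK^{q-1})_I^J.
\]
So the first term yields $-qC_{p+1,q-1}$. Altogether,
\[
\dv V_{p,q}=(n-2p-2q)A_{p,q}+A_{p,q+1}+(q+1)C_{p,q}-qC_{p+1,q-1}.
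\]
Sum over $p+q=k$. The terms involving $C$ telescope to $(k+1)C_{0,k}=0$,
and the $A_{p,q+1}$ add up to $A_{k+1}-A_{k+1,0}$.
\end{proof}

Now assume that $h_{(1)}=0$. Put $\Rho=-h^{-1}h_{(2)}$ and
$W=R(h)-\Rho\wedge\delta$, where $\wedge$ is the Kulkarni--Nomizu product.
For Poincar\'e--Einstein metrics with $n\ge3$, these are the Schouten and
Weyl tensors of $h$. Define a function on $M$ by
\[
\Pi_N=\sum_{p+q=N}\frac{\delta^I_J(W^p\Rho^q)_I^J}{4^pp!}.
\]

\begin{lem}\label{asym}
If $h_{(1)}=0$, then $K$ and $\RR$ are $O(r^2)$, and
$A_N=r^{2N}\Pi_N+O(r^{2N+1})$. If $2N=n$, then $\Pi_N=\Pf(h)$.
\end{lem}

\begin{proof}
We have $K=r^2\Rho+O(r^3)$. For $i,c,l\ge1$, \eqref{cod} shows that
$\RR_{ic}{}^{l0}=O(r^3)$, since tangential unit vectors carry a factor $r$.
For $i=0$ it gives
\[
\RR_{0c}{}^{l0}=(-r\partial_rK+2K+K^2)_c^l=O(r^3).
\]
On tangential indices, the Gauss equation reads
$r^2R(h_r)=\RR+K\wedge\delta+\frac12K\wedge K$, so $\RR=r^2W+O(r^3)$ there.
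This proves the first two claims.

Let $2N=n$ and expand $\Pf_N(W+\Rho\wedge\delta)$ binomially. Under the
Kronecker symbol, each factor $\Rho\wedge\delta$ may be replaced by
$4\Rho\otimes\delta$. In the term with $q$ such factors, contracting the
$q$ identities produces $q!$, because the symbol has $n$ pairs of
indices. That term is therefore $\delta^I_J(W^p\Rho^q)_I^J/4^pp!$ with
$p=N-q$.
\end{proof}

Fix $N\ge1$, put $\alpha_k=(-2)^{N-k}(N-k)!$, and define
\begin{equation}\label{YZ}
Y=\sum_{k=1}^{N-1}\alpha_{k+1}V_k,\qquad
Z=\sum_{\ell=1}^N\alpha_\ell\Pf_\ell(\RR)
-(n-2N)\sum_{k=1}^{N-1}\alpha_{k+1}C_k.
\end{equation}
Write $Y=Y^\nu\nu+Y^\top$, and regard $Y^\top$ as an $r$-dependent vector
field on $M$.

\begin{thm}\label{allN}
If $h_{(1)}=0$, then for all $n\ge2$ and $N\ge1$,
\begin{multline*}
\frac{Q_{2N}}{2^{N-1}(N-1)!}=\Pi_N
-\sum_{j=0}^{2N-1}\T_j^*\left(\tfrac n2-N\right)
\Big((vZ)_{2N-j}\\+j\,(vY^\nu)_{2N-j}+\dv_h(vY^\top)_{2N-j}\Big).
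\end{multline*}
\end{thm}

\begin{proof}
Proposition \ref{key} can be written as
\[
\dv V_k-(n-2N)B_k=(2N-2k)A_k+A_{k+1}-\Pf_{k+1}(\RR)+(n-2N)C_k.
\]
Multiply by $\alpha_{k+1}$ and sum over $1\le k\le N-1$. Since
$(2N-2k)\alpha_{k+1}=-\alpha_k$ and $A_1=\tr K+\Pf_1(\RR)$, we obtain
\begin{equation}\label{divY}
\dv Y-(n-2N)Y^\nu=A_N-\alpha_1\tr K-Z.
\end{equation}
For every smooth vector field $X$ tangent to the boundary,
\[
v\dv X=(n-r\partial_r)(vX^\nu)+\dv_h(vX^\top).
\]
Hence the coefficient of $r^{2N}$ in $v(\dv X-(n-2N)X^\nu)$ has integral
zero. Take $X=UY$ with $U=\sum_{j<2N}r^j\T_j(\frac n2-N)f$. By
\eqref{divY},
\[
\int_M\Big(vU(A_N-\alpha_1\tr K-Z)+v\,Y(U)\Big)_{2N}=0.
\]
The term with $A_N$ equals $\int_Mf\Pi_N$ by Lemma \ref{asym}. Since
$v\tr K=-r\partial_rv$, Theorem \ref{A} shows that the term with $\tr K$
equals $\alpha_1\int_Mf\QQ_{2N}$. In the remaining terms we insert
$Y(U)=-Y^\nu r\partial_rU+Y^\top(U)$ and integrate by parts. The claim
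follows because $f$ is arbitrary and
$-4Nc_N\alpha_1=1/(2^{N-1}(N-1)!)$.
\end{proof}

For $2N=n$ we set
\begin{equation}\label{Ddef}
\DD=\sum_{j=0}^{n-1}\T_j^*(0)\Big(j\,(vY^\nu)_{n-j}+\dv_h(vY^\top)_{n-j}\Big).
\end{equation}
This is a natural divergence by \eqref{adj}. It remains to evaluate the
terms involving $Z$. The use of a product of shifted Laplacians for this
purpose is modeled on \cite{CKLTY}; see also \cite{BD}.

\begin{proof}[Proof of Theorem \ref{B}]
Changing $h_r$ by $O(r^{n+1})$ affects none of the quantities in
question, so we may assume that $h_r$ is an even polynomial in $r$. Put
\[
\phi^{(\ell)}=\Pf_\ell(\RR),\qquad
\phi^{(k+1)}=\big(\Delta_{g_+}+2k(n-2k)\big)\phi^{(k)}.
\]
These functions are even in $r$. By Lemma \ref{asym}, \eqref{ind} and
induction, $\phi^{(k)}=O(r^{2k})$ for $\ell\le k\le m$. So $\PP_\ell$
exists. The function $\phi^{(m)}$ depends only on $g_+$, and replacing $h$
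by $e^{2\varphi}h$ multiplies $r$ by $e^\varphi+O(r)$. Hence
$\PP_\ell\vol(h)$ does not depend on $h$.

Let $U=\sum_{j<n}r^j\T_j(0)f$. Then $\Delta_{g_+}U=O(r^n)$, so Proposition
\ref{green} gives $\int_M(vU\Delta_{g_+}\phi^{(k)})_n=0$. Consequently
\[
\int_M(vU\phi^{(k+1)})_n=2k(n-2k)\int_M(vU\phi^{(k)})_n,\qquad
\int_M(vU\phi^{(m)})_n=\int_Mf\PP_\ell.
\]
Since $\prod_{k=\ell}^{m-1}2k(n-2k)=4^{m-\ell}(m-\ell)!(m-1)!/(\ell-1)!$,
this means that
\[
\alpha_\ell\sum_{j=0}^{n-1}\T_j^*(0)\big((v\Pf_\ell(\RR))_{n-j}\big)
=(-2)^{\ell-m}\frac{(\ell-1)!}{(m-1)!}\,\PP_\ell.
\]
Theorem \ref{allN} for $N=m$ and Lemma \ref{asym} now give \eqref{DS}.

For a Poincar\'e--Einstein metric,
$2\Pf_1(\RR)=\scal(g_+)+n(n+1)=O(r^{n+1})$, so $\PP_1=0$. The ambient
metric is the cone $-d\varsigma^2+\varsigma^2g_+$, where $\varsigma=rt$ and
$M$ sits at $t=1$, $r=0$ \cite[Chapter 4]{FG}. On this cone
\[
\Pf_\ell(\tilde R)=\varsigma^{-2\ell}\Pf_\ell(\RR),\qquad
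\tilde\Delta(\varsigma^{-2k}\phi)
=\varsigma^{-2k-2}\big(\Delta_{g_+}+2k(n-2k)\big)\phi,
\]
which proves the last assertion.
\end{proof}

We illustrate the theorem for Branson's $Q$-curvature.

\begin{ex}
For $n=4$ we have $\PP_2=\frac18|W|^2$ and $\T_2(0)=\frac14\Delta$. Up to
terms which do not affect \eqref{Ddef}, $Y=(\tr K)\nu$. So
$\DD=\frac12\Delta\tr\Rho$, and \eqref{DS} is the classical identity
\[
Q_4=2\Pf(h)-\tfrac14|W|^2-\Delta\tr\Rho.
\]
\end{ex}

\begin{ex}
In the next two dimensions,
\[
Q_6=8(\Pf-\DD)+2\PP_2-8\PP_3,\qquad
Q_8=48(\Pf-\DD)-2\PP_2+8\PP_3-48\PP_4.
\]
The first formula can be tested on the product of the unit sphere $S^2$
and a flat torus $T^4$, which is neither Einstein nor conformally flat.
There $\Pf=\DD=0$. The expansion of the ambient metric gives
$Q_6=-384v_6=\frac{12}{25}$, $\PP_2=\frac{21}{50}$ and
$\PP_3=\frac9{200}$, as required.
\end{ex}

\section{General metrics and submanifolds}\label{general}

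We reduce Theorem \ref{C} to the Einstein case by deforming $g_+$ in a way
which involves no choices. For an asymptotically hyperbolic metric $g$,
put $E(g)=\Ric(g)+ng$. In this section, norms, traces of $E$ and orders of
vanishing refer to the asymptotically hyperbolic metric.

Recall from \cite{FG} that there is an even polynomial $h^0_r$ of degree
at most $n$, whose coefficients are natural in $h$, such that
$g_h=r^{-2}(dr^2+h_r^0)$ satisfies
\begin{equation}\label{PE}
E=O(r^n),\qquad\tr E=O(r^{n+1}).
\end{equation}
We also use the standard linearization of $E$ in normal form. Adding
$r^j\kappa+O(r^{j+1})$ to $h_r$, $j\ge1$, changes $E$ by
\begin{equation}\label{lin}
\tfrac j2\,r^{j-2}\big((n-j)\kappa+(\tr_h\kappa)h
-(j-2)(\tr_h\kappa)\,dr^2\big)
\end{equation}
up to a tensor of norm $O(r^{j+1})$. The trace of \eqref{lin} is
$j(n+1-j)r^j\tr_h\kappa$ to leading order. By induction, these formulas
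show the following. If $E(g)=O(r^j)$ with $1\le j\le n$, then the normal
form of $g$ relative to any $h$ satisfies
\begin{equation}\label{kappa}
h_r=h_r^0+r^j\kappa+O(r^{j+1}).
\end{equation}
If moreover $\tr E(g)=O(r^{j+1})$, then $\tr_h\kappa=0$.

\begin{lem}\label{improve}
Starting with $g=g_+$, perform for $j=1,\dots,n$ the two substitutions
\[
g\mapsto\Big(1-\frac{\tr E(g)}{n(j+1)(n+1-j)}\Big)g,\qquad
g\mapsto g-\frac2{j(n-j)}E(g),
\]
omitting the second one for $j=n$. The result $g^\circ$ is an
asymptotically hyperbolic metric near $M$. It satisfies
$g^\circ-g_+=O(r)$ and \eqref{PE}.
\end{lem}

\begin{proof}
We show that $E=O(r^j)$ at the beginning of step $j$. For $j=1$ this holds
for all asymptotically hyperbolic metrics. Suppose it holds for $j$. If
$\phi=O(r^j)$, passing to $(1+2\phi)g$ preserves $E=O(r^j)$ and changes
$\tr E=\scal+n(n+1)$ by
\[
2n(n+1)\phi-2n\Delta\phi+O(r^{j+1})=2n(j+1)(n+1-j)\phi+O(r^{j+1}).
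\]
So after the first substitution $\tr E=O(r^{j+1})$. For $j=n$ this is
\eqref{PE}.

For $j<n$ we now have \eqref{kappa} with $\tr_h\kappa=0$. By
\eqref{lin}, $E=\frac12j(n-j)r^{j-2}\kappa$ up to a tensor of norm
$O(r^{j+1})$. The second substitution thus produces a metric which
differs from $g_h$ by $O(r^{j+1})$ in these coordinates. It satisfies
$E=O(r^{j+1})$.
\end{proof}

\begin{prop}\label{compare}
Let $I$ be a global conformal invariant and put $I_0(h)=I(g_h,h)$. Then
$\int_MI_0(h)$ is conformally invariant, and $I(g_+,h)-I_0(h)$ is the sum
of a local conformal invariant and a natural divergence.
\end{prop}

\begin{proof}
Since $I$ has order $n$, it involves $h_{(n)}$ only through a multiple of
$\tr_hh_{(n)}$, and it involves no higher coefficient. By Lemma
\ref{improve} and \eqref{kappa},
\[
I(g^\circ,h)=I_0(h)
\]
for every $h$ in the conformal class. As $g^\circ$ does not depend on $h$,
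the first claim follows.

Put $k=g^\circ-g_+$ and $g_\tau=g_++\tau k$ for $0\le\tau\le1$. Near $M$,
these are asymptotically hyperbolic metrics with the same conformal
infinity. For a symmetric tensor $k'$ such that $r^2k'$ is smooth and
vanishes on $M$, let
\[
I'_\tau(k')=\partial_t|_{t=0}\,I(g_\tau+tk',h).
\]
The Taylor coefficients of a normal form are obtained by universal
recursions, and $h_{(j)}$ depends only on the metric modulo $O(r^{j+1})$.
So $I'_\tau(k')$ is obtained by applying natural differential operators,
polynomial in $\tau$, to the Taylor coefficients of $r^2k'$ of order at
most $n$. Furthermore, $\int_MI'_\tau(k')\vol(h)$ does not depend on $h$,
because $I$ is a global conformal invariant.

For $f\in C^\infty(M)$, let $U_f=\sum_{j<n}r^j\T_j(0)f$. Modulo $O(r^n)$,
this is the unique extension of $f$ with $\Delta_{g_+}U_f=O(r^n)$. Since
$k=O(r)$, the tensor $U_fk$ is independent of $h$ modulo $O(r^{n+1})$.
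Define a natural differential operator on $M$ by
\[
A(f)=\int_0^1I'_\tau(U_fk)\,d\tau.
\]
Then $\int_MfA^*(1)\vol(h)=\int_MA(f)\vol(h)$ is independent of $h$ for
every $f$. Hence $A^*(1)$ is a local conformal invariant. On the other
hand $U_1=1$, so
\[
A(1)=I(g^\circ,h)-I(g_+,h)=I_0(h)-I(g_+,h).
\]
By \eqref{adj}, $A^*(1)-A(1)$ is a natural divergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Proposition \ref{compare} it suffices to decompose $I_0$, which is a
linear combination of complete contractions of order $n$ in the
curvature of $h$ and its derivatives. For odd $n$ there are no such
contractions, so $I_0=0$. For even $n$, Alexakis' theorem \cite{A} states
that such a scalar with conformally invariant integral is the sum of a
multiple of the Pfaffian, a local conformal invariant and a natural
divergence.

We saw in Section \ref{master} that $\QQ_n$ is a global conformal
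invariant. In this case $I_0$ is a multiple of Branson's $Q_n$ for even
$n$, and Theorem \ref{B} can be used instead of \cite{A}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sub}]
Let $M$ be a hypersurface for a metric $g$, and choose one side of it. The
singular Yamabe condition determines $\sigma$ modulo $O(\sigma^{n+2})$,
and the determined Taylor coefficients are natural hypersurface scalars
\cite{GW}. So $g_+=\sigma^{-2}g$ is determined by the conformal class of
$g$ modulo $O(r^{n+1})$, and the $h_{(j)}$ with $j\le n$ are natural
hypersurface tensors. Local conformal invariants of $g_+$ are therefore
local conformal invariants of the hypersurface. Thus (a) follows from
Theorem \ref{C}.

In \cite{CGK}, the extrinsic $Q$-curvature is that of the metric $g_+$
induced on the formal minimal extension of $M$ into the
Poincar\'e--Einstein space of the background. This metric is even, and
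its coefficients $h_{(j)}$, $j\le n$, are natural submanifold tensors.
Modulo $O(r^{n+1})$ and diffeomorphisms fixing $M$, it is determined by
the conformal class of the background. So (b) follows from Theorem
\ref{B}.

For (c), let $I(g)$ be the given scalar. Then
$(g_+,h)\mapsto I(r^2g_+)$ is a natural scalar of order $n$. It is a
global conformal invariant, because the metrics $r^2g_+$ belonging to
different $h$ are conformal to each other. Apply Theorem \ref{C} to it,
with the singular Yamabe metric $g_+$. It remains to show that
$I(r^2g_+)-I(g)$ is a natural divergence.

Write $r^2g_+=e^{2\omega}g$. Then $\omega=0$ on $M$, and its normal Taylor
coefficients $\omega_1,\dots,\omega_n$ are natural. For any function
$\eta$ vanishing on $M$,
\[
\partial_t|_{t=0}\,I(e^{2\tau\omega+2t\eta}g)=\sum_{j=1}^nG_j(\tau)(\eta_j),
\]
with natural operators $G_j(\tau)$ which are polynomial in $\tau$. The
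integral over $M$ vanishes for every $\eta$, so $G_j(\tau)^*(1)=0$. By
\eqref{adj}, each $G_j(\tau)(\omega_j)$ is a natural divergence. Now take
$\eta=\omega$ and integrate over $0\le\tau\le1$. If $I$ does not depend on
the choice of side, averaging over both sides gives a decomposition with
the same property.
\end{proof}

\section{Singular Yamabe metrics in odd dimensions}\label{odd}

We return to the coordinates $(s,x)$. The singular Yamabe condition is
equivalent to $a+2s\rho=1+O(s^{n+1})$ \cite{JO}, and
$\Delta_gs=v^{-1}\partial_sb$. Hence, for $1\le i\le n$,
\[
v_i-b_i=2(v\rho)_{i-1},\qquad ib_i=-(n+1)(v\rho)_{i-1}-(v\J)_{i-2}.
\]
Eliminating $b_i$ gives
\begin{equation}\label{rec}
iv_i+(v\J)_{i-2}=(2i-n-1)(v\rho)_{i-1}.
\end{equation}
The same relations turn \eqref{QF} into
\begin{equation}\label{rho}
\QQ_N=\sum_{j=0}^{N-1}\T_j^*\left(\tfrac{n-N}2\right)
\big((N-1)(v\rho)_{N-j-1}-(v\J)_{N-j-2}\big)
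\end{equation}
for all $n$ and $N\le n$. This special case of Theorem \ref{A} can also be
extracted from the factorization of residue families in
\cite[Theorem 1]{JO}. By \eqref{rec}, the argument of $\T_j^*$ in
\eqref{rho} equals
\begin{equation}\label{frac}
\frac{(N-1)(N-j)v_{N-j}+(n-N+2j)(v\J)_{N-j-2}}{2N-n-1-2j}
\end{equation}
whenever the denominator is nonzero.

\begin{proof}[Proof of Theorem \ref{D}]
Part (i) is \eqref{rec} for $i=\mu$. The first statement of (ii) follows
from \eqref{rho} and \eqref{frac} for $N=n$. For $n=3$ the singular term
has $j=1$. The operator $\T_1(\lambda)$ is multiplication by
$\lambda t_1(\lambda)$, so $\T_1(0)=0$.

For (iii), let $M=S^2\times T^{n-2}$ be the product of the unit sphere and
the flat torus $(\mathbb R/2\pi\mathbb Z)^{n-2}$. For a positive integer
$\xi$, put $\beta=\frac12\cos(\xi x_1)$, where $x_1$ is a coordinate on the
torus. Let $\sigma=s$ and $g=a^{-1}ds^2+h_s$, where
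\[
a=1+\beta s^\mu,\qquad
h_s=a^{1/n}\big(e^{2(n-2)\psi}h_{S^2}+e^{-4\psi}h_T\big).
\]
Here $\psi(s,x)$ is a function with $\psi(0,x)=0$, to be chosen below. For
every such $\psi$ we have $v=1$ and $b=a$.

The shape operator of the level sets of $s$ has trace
$H=\partial_s(a^{1/2})$. Its trace-free part has squared norm
$2n(n-2)a(\partial_s\psi)^2$. The Gauss and Riccati equations give
\begin{gather*}
\scal(g)=\Phi-2n(n-2)a(\partial_s\psi)^2,\\
\Phi=\scal(h_s)-\tfrac{n+1}nH^2-2a^{1/2}\partial_sH
-2a^{1/2}\Delta_{h_s}(a^{-1/2}).
\end{gather*}
The function $\Phi$ contains no $s$-derivative of $\psi$. At $s=0$ it equals
$2$ if $\mu\ge3$, and $2-2\beta$ if $\mu=2$, so it is positive. Hence the
equation
\[
\partial_s\psi=\big(\Phi/(2n(n-2)a)\big)^{1/2}
\]
has a unique formal solution with $\psi(0,x)=0$. Borel's lemma provides a
smooth $\psi$ with $\J=O(s^\infty)$. Then
$(n+1)\rho=-\mu\beta s^{\mu-1}+O(s^\infty)$, so that
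$a+2s\rho=1+O(s^\infty)$. The singular Yamabe condition is thus satisfied.

Put $k=N-\mu$, so that $0\le k\le\mu-1$ and $k\ne1$. Only the term $j=k$
survives in \eqref{holo}, and
\[
\QQ_N=-\tfrac{N-1}2\,\T_k^*\left(\tfrac{n-N}2\right)(\beta).
\]
The function $\beta$ enters the equation for $\partial_s\psi$ only at order
$s^{\mu-2}$. So modulo $O(s^{\mu-1})$, the function $\psi$ is independent
of $x$ and $\xi$, and
\[
D_s=e^{-2(n-2)\psi}\Delta_{S^2}+e^{4\psi}\Delta_T.
\]
Write $D_s=\sum_is^iD_{(i)}$. For $j\le k$ and $\lambda=\frac{n-N}2$, the
recursion for the operators $\T_j$ is
\[
j(N-j)\T_j=\sum_{i\ge0}D_{(i)}\T_{j-2-i}.
\]
These operators are therefore real polynomials in $\Delta_{S^2}$ and
$\Delta_T$. In particular, they are self-adjoint. Moreover,
$\T_j(\beta)=p_j(-\xi^2)\beta$ for a polynomial $p_j$ of degree at most
$\lfloor j/2\rfloor$. Its coefficient $\gamma_j$ in that degree satisfies
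$\gamma_0=1$, $\gamma_1=0$ and
\[
j(N-j)\gamma_j=
\begin{cases}
\gamma_{j-2},& j\ge2\text{ even},\\
\gamma_{j-2}+4\,\partial_s\psi(0)\,\gamma_{j-3},& j\ge3\text{ odd}.
\end{cases}
\]
Since $\partial_s\psi(0)>0$ and $k\ne1$, we get $\gamma_k>0$. For large
$\xi$, then, $\QQ_N$ is a nonzero multiple of $\beta$.
\end{proof}

\end{document}
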